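\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}
\def\1{{\bf 1}}\def\g{\mathfrak g}\def\h{\mathfrak h}\def\n{\mathfrak n}
\def\fl{\mathfrak l}\def\z{\mathfrak z}\def\cP{\mathcal P}\def\cI{\mathcal I}
\def\cA{\mathcal A}\def\cO{\mathcal O}\def\cW{\mathcal W}
\def\ba{{\bf a}}\def\bc{{\bf c}}\def\ch{{\rm ch}\,}\def\pr{{\rm pr}}
\def\mult{{\rm mult}}\def\Ad{{\rm Ad}}
\def\pf{\noindent{\bf Proof: \,}}

\begin{document}

\title[Diagonal embeddings and quasi-lisse affine VOAs]{Diagonal embeddings and quasi-lisse affine vertex operator algebras at non-admissible levels}
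\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, diagonal embeddings are used to study the simple affine vertex operator algebra $L_\g(k,0)$ at an arbitrary rational level $k>-h^\vee$. We show that its irreducible ordinary modules all belong to one Kazhdan--Lusztig cell, and that $L_\g(k,0)$ is quasi-lisse whenever this cell is finite. This proves the sufficiency part of a criterion predicted by Shan, Yan and Zhao, and a conjecture of Adamovi\'c and Vukorepa. As an example, $L_{E_8}(k,0)$ is quasi-lisse whenever the numerator of $k+30$ is $6$ or is at least $9$. As an application, we obtain infinite families of $C_2$-cofinite principal $W$-algebras outside the minimal series.
\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be a finite dimensional simple Lie algebra with dual Coxeter number $h^\vee$, and let $L_\g(k,0)$ be the simple affine vertex operator algebra of level $k\neq -h^\vee$. Its associated variety is a closed cone in $\g$, and $L_\g(k,0)$ is called {\em quasi-lisse} if this cone consists of nilpotent elements. In that case its character satisfies a modular linear differential equation \cite{AK}, and its Drinfeld--Sokolov reductions give $C_2$-cofinite $W$-algebras \cite{A}. It is therefore a basic problem to find the levels at which $L_\g(k,0)$ is quasi-lisse. By \cite{GK}, one may assume that $k+h^\vee=m/u$ for coprime positive integers $m,u$.

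Arakawa \cite{A} proved that $L_\g(k,0)$ is quasi-lisse when $k$ is admissible. For simply laced $\g$, this is the case $m\geq h^\vee$. Non-admissible examples were found by Arakawa and Moreau at some negative integer levels in types $D$ and $E$ \cite{AM1,AM2}. Further examples are $L_{G_2}(-2,0)$ and $L_{B_3}(-2,0)$ \cite{ADFLM}, and $L_{D_4}(-14/3,0)$ \cite{AV}. These results rest on explicit singular vectors, and to our knowledge they cover only finitely many non-admissible levels for each $\g$.

Much more is expected. Xie and Yan \cite{XY} predicted infinite families from four dimensional field theory. Adamovi\'c and Vukorepa \cite{AV} conjectured that, for every odd $u$, $L_{D_4}(-6+4/u,0)$ is quasi-lisse and has a unique irreducible ordinary module. For simply laced $\g$, Shan, Yan and Zhao \cite{SYZ} attached to $m$ a nilpotent orbit and a two-sided cell of the affine Weyl group, and conjectured a formula for the associated variety, first at integer levels and later at rational levels. Their conjecture predicts that $L_\g(k,0)$ is quasi-lisse exactly when the orbit is distinguished, that is, when the cell is finite.

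In this paper we prove the ``if'' part of this prediction, for every simple $\g$ and every $u$ (see Theorem \ref{main}). For simply laced $\g$ the result is explicit (see Theorem \ref{ADE}): $L_\g(k,0)$ is quasi-lisse whenever $m$ belongs to the following set $D(\g)$.
\begin{equation}\label{list}
\begin{array}{c|l}
\g & D(\g)\\ \hline
A_n & m>n\\
D_n & m>n,\ \text{ or $m$ even with } m=n \text{ or } \tfrac{2n+2}{3}\leq m\leq n-2\\
E_6 & m=6,7\ \text{ or } m\geq 9\\
E_7 & m=6,8\ \text{ or } m\geq 10\\
E_8 & m=6\ \text{ or } m\geq 9
\end{array}
\end{equation}
We deduce the conjecture of \cite{AV} (see Corollary \ref{unique}). We also show that the simple principal $W$-algebra with $k+h^\vee=p/q$ is $C_2$-cofinite whenever $\min(p,q)\in D(\g)$ (see Corollary \ref{walg}). Some non-admissible algebras of this kind were studied in \cite{ACK}. We do not prove the ``only if'' part of the prediction.

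Our use of diagonal embeddings follows the work of Lin \cite{Lin} on diagonal cosets. He brackets the triple product $L_{E_8}(k,0)\otimes L_{E_8}(1,0)\otimes L_{E_8}(1,0)$ in two ways, and so carries a finiteness property from algebras where it is known to one where it is not. He then classifies irreducible modules by locating each of them in a multiplicity space, using \cite{KM}, and controlling what these spaces can contain. Our argument has two similar steps, for the product of $L_\g(k,0)$ with two integrable modules. One bracketing shows that every irreducible ordinary module, after translation to a higher level, occurs in such a product (see Theorem \ref{occur}). The other bracketing confines the constituents of the product to certain cells (see Theorem \ref{cell}). Since no rationality is available, locality replaces \cite{KM}, and cells replace the global dimension.

Tensoring with integrable modules is the affine form of Jantzen's translation principle, as in \cite{KT}, and Theorem \ref{cell} is analogous to the description of tensor ideals of tilting modules by cells \cite{O}. A description of the simple highest weight modules by cells was also conjectured by Shan, Yan and Zhao. We understand that Dhillon and F{\ae}rgeman have announced results on that question; we do not use them.

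Here is the plan of the paper. Section 2 collects facts about associated varieties, characters and cells. Section 3 studies irreducible modules under diagonal embeddings. In Section 4, the irreducible ordinary $L_\g(k,0)$-modules are placed in one cell. In Section 5, we prove the criterion for being quasi-lisse and give the examples.

\section{Preliminaries}
\subsection{Basics}
For a vertex algebra $V$, the quotient $R_V=V/C_2(V)$ is a Poisson algebra, and its maximal spectrum $X_V$ is the {\em associated variety} of $V$. We write $V^k$ for the universal affine vertex operator algebra of $\g$ at level $k$, $N_k$ for its maximal ideal, and $L_k=L_\g(k,0)=V^k/N_k$. The ideals of $V^k$ are its $\hat\g$-submodules.

Identify $\g$ with $\g^*$ by the normalized invariant form. Then $R_{V^k}=\C[\g]$, so each $x\in\g$ defines a functional $\chi_x:V^k\to R_{V^k}\to\C$. The variety
$$X_{L_k}=\{x\in\g\mid \chi_x(N_k)=0\}$$
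is closed and stable under the adjoint group.

\begin{theorem}\cite{AK}\label{ak}
A quasi-lisse vertex operator algebra has only finitely many irreducible ordinary modules.
\end{theorem}

The next lemma is a standard consequence of locality (compare \cite[Section 4.5]{LL}).

\begin{lemma}\label{local}
Let $M$ be a module for a vertex algebra $V$, and let $\Sigma\subset V$. Then $S={\rm span}\{v_ny\mid v\in\Sigma,\ n\in\Z,\ y\in M\}$ is a submodule of $M$.
\end{lemma}
\pf Let $a\in V$, $v\in\Sigma$ and $y\in M$. For large $N$, locality shows that $(z_1-z_2)^NY(a,z_1)Y(v,z_2)y$ has coefficients in $S$. The series $Y(a,z_1)Y(v,z_2)y$ lies in $M((z_1))((z_2))$, where $z_1-z_2$ is invertible. Hence it also has coefficients in $S$. \qed

\subsection{Characters of affine Lie algebras}
Let $\h$ be a Cartan subalgebra of $\g$, with simple roots $\alpha_1,\dots,\alpha_r$, fundamental weights $\varpi_i$, weight lattice $P$, Weyl group $W$, Weyl vector $\rho$ and highest root $\theta$. Let $\tilde\g$ be the affine Kac--Moody algebra obtained by adding the derivation to $\hat\g$. We use the notation $\Lambda_0,\delta$ of \cite{K}, and set $\hat\rho=\rho+h^\vee\Lambda_0$.

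From now on, fix $k$ such that $\kappa=k+h^\vee$ is a positive rational number. Set
$$\cP=\{\xi=\bar\xi+\kappa'\Lambda_0+b\delta\mid \bar\xi\in P,\ \kappa'\in\kappa+\Z_{\geq0},\ b\in\R\},\qquad x(\xi)=\bar\xi/\kappa'.$$
We call $\kappa'$ the level of $\xi$. Let $M[\xi]$ and $L[\xi]$ be the Verma module and the irreducible module of highest weight $\xi-\hat\rho$. If $\bar\xi$ is strictly dominant, let $V[\xi]$ be the corresponding Weyl module; the $L[\xi]$ with such $\xi$ are the irreducible ordinary modules. As $\hat\g$-modules, none of these depends on $b$. For $k'\in k+\Z_{\geq0}$, put $\xi_{k'}=k'\Lambda_0+\hat\rho$, so that $V^{k'}=V[\xi_{k'}]$ and $L_{k'}=L[\xi_{k'}]$.

The real roots $\beta$ with $\langle\xi,\beta^\vee\rangle\in\Z$ form a root system $\Delta_a$, which is the same for all $\xi\in\cP$. Its Weyl group $W_a$ is an irreducible affine Weyl group. The simple reflections are the generators $s_1,\dots,s_r$ of $W$ and one further reflection $s_0$. If $\g$ is simply laced and $\kappa=m/u$ in lowest terms, then $s_0$ belongs to the root $\beta_0=-\theta+u\delta$.

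Let $s_{\alpha+n\delta}$ act on $\h^*_\R$ as the reflection in the hyperplane $(x,\alpha)+n=0$. Then $x(w\xi)=w\,x(\xi)$. An element of a $W_a$-orbit in $\cP$ is determined by its image under $x$. Let $A$ be the open fundamental alcove. Each orbit $W_a\xi$ contains a unique $\xi^+$ with $x(\xi^+)\in\bar A$. Define
$$w(\xi)=\text{the longest element } w\in W_a \text{ with } w\xi^+=\xi .$$
This element depends only on the point $x(\xi)$.

Below, a module in the category $\cO$ always has its weights in $\cP-\hat\rho$. For such a module $Y$, define integers $n_Y(\zeta)$ by $\ch Y=\sum_\zeta n_Y(\zeta)\,\ch M[\zeta]$.

\begin{theorem}\cite{DGK,KK}\label{kk}
(1) Each $Y$ in $\cO$ is a direct sum of submodules $\pr_\eta Y$, one for each orbit $W_a\eta$, such that the irreducible subquotients of $\pr_\eta Y$ have the form $L[y\eta]$, $y\in W_a$. The functors $\pr_\eta$ are exact.\\
(2) If $L[\xi']$ is a subquotient of $M[\xi]$, then $\bar\xi$ lies in the convex hull of $W\bar\xi'$.
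\end{theorem}

To see (2), recall from \cite{KK} that $\xi'$ is reached from $\xi$ by steps $\zeta\mapsto\zeta'=s_\beta\zeta$, with $\beta=\alpha+n\delta$ positive and $(\zeta,\beta)>0$. In each step, $\bar\zeta'-\bar\zeta$ is a multiple of $\alpha$ and $|(\bar\zeta,\alpha)|\leq|(\bar\zeta',\alpha)|$. So $\bar\zeta$ lies on the segment from $\bar\zeta'$ to $s_\alpha\bar\zeta'$.

Let $P_{y,z}$ be the Kazhdan--Lusztig polynomials of $W_a$. The elements $C_z=\sum_{y\leq z}P_{y,z}(1)\,y$ form a basis of $\Q[W_a]$. Let $\phi_w$ be the linear functional with $\phi_w(C_z)=\delta_{w,z}$. Thus $\phi_w(y)$ is the value at $1$ of an inverse Kazhdan--Lusztig polynomial, with the sign $(-1)^{\ell(y)-\ell(w)}$.

\begin{theorem}\cite[Theorem 1.1]{KT}\label{kt}
For $\xi\in\cP$, we have
$$\ch L[\xi]=\sum_{y\in W_a}\phi_{w(\xi)}(y)\,\ch M[y\xi^+].$$
\end{theorem}

Let $W_{\eta^+}$ be the stabilizer of $\eta^+$. Then $C_{w(\eta)}v=C_{w(\eta)}$ for $v\in W_{\eta^+}$. Hence Theorem \ref{kt} gives, for every $Y$ in $\cO$,
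\begin{equation}\label{multi}
[Y:L[\eta]]=\frac{1}{|W_{\eta^+}|}\sum_{y}P_{y,w(\eta)}(1)\,n_Y(y\eta^+).
\end{equation}

\subsection{Cells}
Let $\leq_L,\leq_R,\leq_{LR}$ be the Kazhdan--Lusztig preorders on $W_a$, for which the identity is the largest element. By definition,
\begin{equation}\label{order}
\phi_w(C_zh)\neq0\ \text{ for some } h\in\Q[W_a]\quad\Longrightarrow\quad w\leq_Rz .
\end{equation}
For a proper subset $J\subset\{0,\dots,r\}$, let $w_J$ be the longest element of the parabolic subgroup $W_J$. Let $\ba$ be Lusztig's function.

\begin{theorem}\cite{Lu1,Lu2,LX}\label{cells}
(1) If $w\leq_{LR}z$, then $\ba(w)\geq\ba(z)$, with equality only if $w\sim_{LR}z$. Moreover, $\ba(w_J)=\ell(w_J)$.\\
(2) A left cell and a right cell in the same two-sided cell have a common element.\\
(3) Every two-sided cell contains an element $y$ which is shortest in $Wy$.\\
(4) The elements $w\neq1$ with a unique reduced expression form a two-sided cell.\\
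(5) Let $\g$ be simply laced. The two-sided cells are in bijection with the nilpotent orbits of $\g$, and a cell is finite if and only if its orbit is distinguished. For $J\subset\{1,\dots,r\}$, the cell of $w_J$ corresponds to the Richardson orbit of the standard parabolic subalgebra of type $J$.
\end{theorem}

\section{Irreducible modules and diagonal embeddings}
\subsection{Tensor products with integrable modules}
In this section, an {\em integrable module} means an irreducible integrable highest weight $\tilde\g$-module of positive level. A weight of such a module is {\em extremal} if it is conjugate to the highest weight under the Weyl group of $\tilde\g$. Every integral weight of positive level is an extremal weight of some integrable module. The extremal weights have multiplicity one, and they maximize $(\mu,\mu)$ among all weights $\mu$ \cite[Proposition 11.4]{K}. For $Y$ in $\cO$ and $E$ integrable, we have
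\begin{equation}\label{tensor}
n_{Y\otimes E}(\eta)=\sum_\zeta n_Y(\zeta)\,\mult_E(\eta-\zeta),
\end{equation}
and the function $\mult_E$ is $W_a$-invariant.

\begin{lemma}\label{dist}
Let $\xi,\eta\in\cP$, and let $E$ be integrable. Then $\eta'-\xi$ is a weight of $E$ for only finitely many $\eta'\in W_a\eta$. If $\eta-\xi$ is an extremal weight of $E$, then all these $\eta'$ satisfy
$$|x(\eta')-x(\xi)|\leq|x(\eta)-x(\xi)|.$$
\end{lemma}
\pf Let $\kappa'$ and $l$ be the levels of $\xi$ and $E$, and put $\mu'=\eta'-\xi$. A direct calculation, in which the coefficients of $\delta$ cancel, gives
$$\frac{(\xi,\xi)}{\kappa'}+\frac{(\mu',\mu')}{l}-\frac{(\eta',\eta')}{\kappa'+l}=\frac{\kappa'(\kappa'+l)}{l}\,|x(\eta')-x(\xi)|^2 .$$
Here $(\eta',\eta')=(\eta,\eta)$, and $(\mu',\mu')$ is largest when $\mu'$ is extremal. Both assertions follow. \qed

\begin{lemma}\label{trans}
Let $\xi,\eta\in\cP$ be such that $\eta-\xi$ is an extremal weight of an integrable module $E$. Assume that either\\
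(a) $x(\eta)=x(\xi)$, or\\
(b) $x(\eta)$ and $x(\xi)$ both lie in $A$.\\
For $Y$ with $Y=\pr_\xi Y$, set $TY=\pr_\eta(Y\otimes E)$. Then $n_{TY}(y\eta)=n_Y(y\xi)$ for all $y\in W_a$. In particular, $TY=0$ only if $Y=0$. In case (a), $L[\eta]$ is a subquotient of $L[\xi]\otimes E$.
\end{lemma}
\pf In both cases, $x(\eta)$ is the unique point of its orbit nearest to $x(\xi)$. By Lemma \ref{dist}, $g\eta-\xi$ is a weight of $E$ only if $g\eta=\eta$. Also, $\xi$ and $\eta$ have the same stabilizer. So $y\eta-y'\xi$ is a weight of $E$ exactly when $y'\xi=y\xi$, and then it has multiplicity one. The formula now follows from (\ref{tensor}). In case (a) we have $w(\eta)=w(\xi)$, and (\ref{multi}) gives $[TL[\xi]:L[\eta]]=1$. \qed

\begin{lemma}\label{quot}
Let $k'\in k+\Z_{\geq0}$ and $\eta\in\cP$. Suppose that $\mu=\eta-\xi_{k'}$ is an extremal weight of an integrable module $E$, and that $x(\eta)-x(\xi_{k'})$ is dominant. Then $L[\eta]$ is a quotient of $V^{k'}\otimes E$.
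\end{lemma}
\pf Put $x_0=x(\xi_{k'})$ and $x=x(\eta)$. Since $x_0$ is strictly dominant, so is $\bar\eta$, and $\bar\mu=\bar\eta-\rho$ is dominant. Therefore $\mu+\alpha_i$ is not a weight of $E$, because its norm exceeds that of $\mu$. So $\mu$ is the highest weight of an irreducible $\g$-submodule of $E$.

By the tensor identity, $V^{k'}\otimes E$ is induced from the $\g[t]$-module $E$. Hence it has an increasing filtration whose factors are the $V[\xi_{k'}+\mu']$, where $\mu'$ runs through the highest weights of the $\g$-constituents of $E$. By Lemma \ref{dist}, the summand $B=\pr_\eta(V^{k'}\otimes E)$ has a finite filtration by Weyl modules $V[\eta']$, all satisfying
\begin{equation}\label{ball}
|x(\eta')-x_0|\leq|x-x_0|,
\end{equation}
and one of them is $V[\eta]$. We claim that ${\rm Ext}^1_\cO(V[\eta'],L[\eta])=0$ for all these $\eta'$. The surjection $V[\eta]\to L[\eta]$ then extends step by step to $B$, which proves the lemma.

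Suppose that $0\to L[\eta]\to Y\to V[\eta']\to0$ does not split. If the coefficient of $\delta$ in $\eta'$ were at least that in $\eta$, then a $\g$-equivariant lift of the top level of $V[\eta']$ would be killed by $t\g[t]$, and would give a splitting. So that coefficient is smaller. In the contragredient dual $Y^\vee$, the top level therefore generates a quotient of $V[\eta]$. As the sequence does not split, this submodule meets $V[\eta']^\vee$, and so contains its socle $L[\eta']$.

By Theorem \ref{kk}(2), $x'-x$ is a nonzero nonnegative combination of simple roots, where $x'=x(\eta')$. Since $x-x_0$ is dominant,
$$|x'-x_0|^2-|x-x_0|^2=|x'-x|^2+2(x'-x,x-x_0)>0 .$$
This contradicts (\ref{ball}). \qed

\subsection{Modules for quotients of $V^{k'}$}
For a positive integer $l$, there is a diagonal homomorphism $V^{k'+l}\to V^{k'}\otimes L_l$. It is injective, since the target is a free $U(t^{-1}\g[t^{-1}])$-module with $\1\otimes\1$ as a basis element. For an ideal $\cI$ of $V^{k'}$, set
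$$\cI^{(l)}=V^{k'+l}\cap(\cI\otimes L_l).$$
This is the kernel of $V^{k'+l}\to(V^{k'}/\cI)\otimes L_l$.

\begin{lemma}\label{ideal}
Let $k'\in k+\Z_{\geq0}$ satisfy $x(\xi_{k'})\in A$. If $\cI_1,\cI_2$ are ideals of $V^{k'}$ with $\cI_1^{(l)}\subset\cI_2^{(l)}$, then $\cI_1\subset\cI_2$.
\end{lemma}
\pf The point $x(\xi_{k'+l})$ also lies in $A$. So Lemma \ref{trans}(b) applies to $\xi=\xi_{k'}$, $\eta=\xi_{k'+l}$ and $E=L_l$. It shows that $TV^{k'}$ has the same character as its submodule $V^{k'+l}$. Thus $TV^{k'}=V^{k'+l}$, and $T\cI=\cI^{(l)}$ for every ideal $\cI$. By exactness, $T((\cI_1+\cI_2)/\cI_2)=0$. Lemma \ref{trans} now gives $\cI_1\subset\cI_2$. \qed

\vskip.25cm
The main result of this section locates every irreducible ordinary module in a tensor product.

\begin{theorem}\label{occur}
Let $k'\in k+\Z_{\geq0}$ satisfy $x(\xi_{k'})\in A$. Let $U=V^{k'}/\cI$, and let $L[\xi]$ be an irreducible ordinary $U$-module. Then there exist an integrable module $E$ and $\eta\in\cP$ with $x(\eta)=x(\xi)$ such that $L[\eta]$ is a quotient of $U\otimes E$.
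\end{theorem}
\pf Put $\kappa'=k'+h^\vee$. Choose a positive integer $l$ with $l\,x(\xi)\in P$, and set $\eta=\frac{\kappa'+l}{\kappa'}\xi$. Let $E_1$ and $E$ be the integrable modules of level $l$ with extremal weights $\eta-\xi$ and $\eta-\xi_{k'}$, respectively.

By Lemma \ref{trans}(a), $L[\eta]$ is a subquotient of the $U\otimes L_l$-module $L[\xi]\otimes E_1$. Hence $\cI^{(l)}$ acts as zero on $L[\eta]$. Since $x(\eta)-x(\xi_{k'})=(\bar\xi-\rho)/\kappa'$ is dominant, Lemma \ref{quot} provides a surjection $\pi:V^{k'}\otimes E\to L[\eta]$. Its kernel contains
$$S={\rm span}\{v_ny\mid v\in\cI^{(l)},\ n\in\Z,\ y\in V^{k'}\otimes E\}.$$
By Lemma \ref{local}, $S$ is a submodule for the whole algebra $V^{k'}\otimes L_l$. As $E$ is irreducible, $S=\cI_1\otimes E$ for an ideal $\cI_1$ of $V^{k'}$.

Now $\cI^{(l)}$ acts as zero on $(V^{k'}/\cI_1)\otimes E$. This is a faithful module for $(V^{k'}/\cI_1)\otimes L_l$, because $L_l$ is simple. Hence $\cI^{(l)}\subset\cI_1^{(l)}$, and $\cI\subset\cI_1$ by Lemma \ref{ideal}. Thus $\pi$ vanishes on $\cI\otimes E$. \qed

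\section{Irreducible ordinary modules and cells}
Set $w_k=w(\xi_k)$, and let $\bc_k$ be the two-sided cell containing $w_k$. In this section, we show that the irreducible ordinary $L_k$-modules belong to $\bc_k$, and we explain how to recognize this cell.

\begin{lemma}\label{up}
Let $\xi,\eta\in\cP$, and let $E$ be integrable. If $L[\eta]$ is a subquotient of $L[\xi]\otimes E$, then $w(\xi)\leq_Rw(\eta)$.
\end{lemma}
\pf Put $w=w(\xi)$ and $h=\sum_{g\in W_a}\mult_E(\eta^+-g\xi^+)\,g$. This is a finite sum, by Lemma \ref{dist}. For $z\in W_a$, Theorem \ref{kt} and (\ref{tensor}) give
$$n_{L[\xi]\otimes E}(z\eta^+)=\sum_{g}\phi_w(zg)\,\mult_E(z\eta^+-zg\xi^+)=\phi_w(zh).$$
By (\ref{multi}), the multiplicity of $L[\eta]$ is $|W_{\eta^+}|^{-1}\phi_w(C_{w(\eta)}h)$. Now apply (\ref{order}). \qed

\begin{lemma}\label{down}
If $\xi\in\cP$ has level $\kappa$ and $\bar\xi$ is strictly dominant, then $w(\xi)\leq_Rw_k$.
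\end{lemma}
\pf Put $w=w(\xi)$. Define $f:P\to\Z$ by $f(\bar\zeta)=n_{L[\xi]}(\zeta)$ for $\zeta\in W_a\xi$, and $f=0$ elsewhere. This function is $W$-skew, since $L[\xi]$ is $\g$-locally finite, and $f(\bar\xi)=1$. If $f(\bar\zeta)\neq0$, then $\zeta\leq\xi$ and $(\zeta,\zeta)=(\xi,\xi)$, so $|\bar\zeta|\geq|\bar\xi|$.

Let $F$ be the irreducible $\g$-module of highest weight $\lambda=\bar\xi-\rho$, and set
$$\psi(\beta)=\sum_{\gamma\in P}\mult_F(\gamma)f(\beta+\gamma).$$
Then $\psi$ is $W$-skew. Every weight $\gamma\neq\lambda$ of $F$ satisfies $|\rho+\gamma|<|\rho+\lambda|$, so $\psi(\rho)=1$.

The weights $\xi^+$ and $\xi_k^+$ have the same level, and $W_a$ acts on the finite parts of such weights by affine maps with linear parts in $W$. As in the previous proof, we obtain
$$\psi(\overline{z\xi_k^+})=\phi_w(zh),\qquad h=\sum_{g\in W_a}\mult_F(\overline{g\xi^+}-\overline{\xi_k^+})\,g\in\Q[W_a].$$
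Hence $\phi_w(C_{w_k}h)=\sum_{z\leq w_k}P_{z,w_k}(1)\,\psi(\overline{z\xi_k^+})$.

Let $z\leq w_k$ and $\zeta=z\xi_k^+$. Then $\zeta\geq\xi_k$, so $|\bar\zeta|\leq|\rho|$. If $\psi(\bar\zeta)\neq0$, then $\bar\zeta$ is regular, which forces $\bar\zeta\in W\rho$. In that case $\zeta\in W\xi_k$, and $\zeta\geq\xi_k$ gives $\zeta=\xi_k$. Therefore
$$\phi_w(C_{w_k}h)=\sum_{z\xi_k^+=\xi_k}P_{z,w_k}(1)>0,$$
and (\ref{order}) applies. \qed

\begin{theorem}\label{cell}
If $L[\xi]$ is an irreducible ordinary $L_k$-module, then $w(\xi)$ lies in the right cell of $w_k$. In particular, if $\bc_k$ is finite, then $L_k$ has only finitely many irreducible ordinary modules.
\end{theorem}
\pf Choose a positive integer $l$ such that $l\,x(\xi)\in P$ and $x(\xi_{k+l})\in A$. Let $U$ be the image of $V^{k+l}$ in $L_k\otimes L_l$, and put $\xi'=\frac{\kappa+l}{\kappa}\xi$. By Lemma \ref{trans}(a), $L[\xi']$ is a subquotient of $L[\xi]\otimes E_1$ for an integrable module $E_1$ of level $l$. So $L[\xi']$ is an irreducible ordinary $U$-module.

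By Theorem \ref{occur}, there exist $\eta$ with $x(\eta)=x(\xi)$ and an integrable module $E$ such that $L[\eta]$ is a quotient of $U\otimes E$. We now change the bracketing:
$$U\otimes E\subset(L_k\otimes L_l)\otimes E=L_k\otimes(L_l\otimes E).$$
The module $L_l\otimes E$ is a direct sum of integrable modules \cite[Section 10.7]{K}. Hence $L[\eta]$ is a subquotient of $L_k\otimes E'$ for one of these summands $E'$. Lemma \ref{up} gives $w_k\leq_Rw(\eta)=w(\xi)$, and Lemma \ref{down} gives the opposite inequality.

Finally, at a fixed level there are only finitely many possibilities for $\xi^+$ modulo $\R\delta$, and $\xi=w(\xi)\xi^+$. This proves the last assertion. \qed

\vskip.25cm
Let $d_k$ be the number of positive roots in $\Delta_a$ which are orthogonal to $\xi_k$.

\begin{proposition}\label{which}
Let $\zeta=\zeta^+\in\cP$ have level $\kappa$ and stabilizer $W_J$. If $\ell(w_J)=d_k$, then $w_J\in\bc_k$.
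\end{proposition}
\pf We first show that $w_J\leq_{LR}w_k$, without any assumption on $\ell(w_J)$. Elements of one right cell have the same left descent set, and elements of one left cell have the same right descent set. So Theorem \ref{cells}(2),(3) give an element $y\sim_{LR}w_J$ which is shortest in $Wy$ and longest in $yW_J$. For $1\leq i\leq r$, the root $y^{-1}\alpha_i$ is positive. It is not a root of $W_J$, since $y$ makes all positive roots of $W_J$ negative. Thus $(y\zeta,\alpha_i)>0$. Also $w(y\zeta)=y$. Lemma \ref{down} now gives $y\leq_Rw_k$.

Let $W_I$ be the stabilizer of $\xi_k^+$, so that $\ell(w_I)=d_k$. We have just shown that $w_I\leq_{LR}w_k$. Also $w_k\leq_Lw_I$, because $w_k$ is longest in $w_kW_I$. Hence $\ba(w_k)=d_k$. If $\ell(w_J)=d_k$, then $w_J\sim_{LR}w_k$ by Theorem \ref{cells}(1). \qed

\section{Quasi-lisse affine vertex operator algebras}
\subsection{The criterion}
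To apply Theorem \ref{cell}, we need a converse of Theorem \ref{ak} for $L_k$. We obtain it from the generalized Wakimoto realization of Feigin and Frenkel, which we now recall from \cite[Section 6.3]{F}.

Let $\g=\n_-\oplus\fl\oplus\n$ be the decomposition attached to a proper standard Levi subalgebra $\fl$. Let $\z$ be the center of $\fl$, and let $\fl'=[\fl,\fl]$. Choose $\h$-homogeneous coordinates $y_\alpha$ on $\exp\n$, viewed as the open cell of the partial flag variety. Let $\cA$ be the $\beta\gamma$-system with generators $a_\alpha$ of weight $1$ and $a^*_\alpha$ of weight $0$. Let $\pi$ be the Heisenberg vertex algebra of $\z$ for the form $\kappa(\cdot,\cdot)$. There is a graded homomorphism
\begin{equation}\label{wak}
\begin{gathered}
\iota:V^k\to B=\cA\otimes L(\fl')\otimes\pi,\\
\iota(v)=\sum_\alpha:\!P^\alpha_v(a^*)a_\alpha\!:+\sum_\alpha R^\alpha_v(a^*)\partial a^*_\alpha+S_v(a^*)\qquad(v\in\g).
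\end{gathered}
\end{equation}
Here $L(\fl')$ is the simple affine vertex algebra of $\fl'$ at suitably shifted levels; we have composed the map of \cite{F} with the projection onto it. The sum $\sum P^\alpha_v\partial/\partial y_\alpha$ is the vector field defined by $v$, the $R^\alpha_v$ are polynomials, and $S_v:\exp\n\to\fl$ sends $n$ to the $\fl$-component of $\Ad(n^{-1})v$. In particular, $\iota(v)\in\cA$ for $v\in\n$, and $\iota(v)\in v+\cA$ for $v\in\fl$.

\begin{proposition}\label{family}
Suppose that $X_{L_k}$ contains a semisimple element $x$ with centralizer $\fl$. Then $\iota(N_k)=0$.
\end{proposition}
\pf Choose a basis $h_1,\dots,h_s$ of $\z$ with $(x,h_j)=\delta_{1,j}$. The space $\pi$ is the polynomial ring in the variables $h_j(-n)$, $n\geq1$. Put $\tau=h_1(-1)$, and let $\pi'$ be the polynomial ring in the other variables. Then $B=(B_1\otimes\pi')[\tau]$, where $B_1=\cA\otimes L(\fl')$ is a simple vertex algebra.

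Suppose that the graded $\hat\g$-submodule $\Sigma=\iota(N_k)$ is nonzero. Let $\Sigma_d\subset B_1\otimes\pi'$ be the space of coefficients of $\tau^d$ in the elements of $\Sigma$ of degree at most $d$ in $\tau$. For $v\in\g$, let $\sigma_v$ be the function $n\mapsto(\Ad(n)x,v)$ on $\exp\n$; it is the coefficient of $h_1$ in $S_v$. By (\ref{wak}),
$$\iota(v)_n=\tau\,\sigma_v(a^*)_n+(\text{terms which do not raise the degree in }\tau).$$
So $\sigma_v(a^*)_n\Sigma_d\subset\Sigma_{d+1}$. Since $\sigma_{h_1}=1$, the spaces $\Sigma_d$ increase with $d$. Their union $\Sigma_\infty$ is nonzero. It is stable under the modes of all $\sigma_v(a^*)$, and under the modes of $\iota(\n)$ and $\iota(\fl')$, which lie in $B_1$.

These elements generate the vertex algebra $B_1$. Indeed, $n\mapsto\Ad(n)x$ is an isomorphism of $\exp\n$ onto $x+\n$, so the $\sigma_v(a^*)$ generate $\C[a^*]$. The vector fields of $\n$ are related to the $\partial/\partial y_\alpha$ by a triangular matrix, so $\iota(\n)$ then yields all the $a_\alpha$. Finally, $\iota(\fl')$ yields $\fl'$.

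As $B_1$ is simple, it follows that $\Sigma_\infty=B_1\otimes\Sigma'$ for a nonzero subspace $\Sigma'\subset\pi'$. The operators $\iota(h)_n$, with $h\in\z$ and $n\geq1$, show that $\Sigma'$ is stable under all partial derivatives of $\pi'$. Hence $1\in\Sigma'$. Taking a homogeneous component, we find $v\in N_k$ with
$$\iota(v)=\tau^d+\sum_{j<d}\tau^jb_j,\qquad b_j\in B_1\otimes\pi' \text{ of weight } d-j>0 .$$

Let $\chi:B\to R_B\to\C$ be the character which sends $a_\alpha$, $a^*_\alpha$ and $\fl'$ to $0$, and sends $h\in\z$ to $(x,h)$. By (\ref{wak}), $\chi\circ\iota=\chi_x$. On the other hand, $\chi(\tau)=1$ and $\chi(b_j)=0$. So $\chi_x(v)=1$, which contradicts $x\in X_{L_k}$. \qed

\vskip.25cm
We can now prove our main theorem.

\begin{theorem}\label{main}
Let $\g$ be a finite dimensional simple Lie algebra, and let $k+h^\vee$ be a positive rational number. Then\\
(1) $L_\g(k,0)$ is quasi-lisse if and only if it has finitely many irreducible ordinary modules.\\
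(2) If the two-sided cell $\bc_k$ is finite, then $L_\g(k,0)$ is quasi-lisse.
\end{theorem}
\pf (1) One direction is Theorem \ref{ak}. Suppose that $L_k$ is not quasi-lisse. As $X_{L_k}$ is closed and stable under the adjoint group, it contains a nonzero semisimple element. We may assume that its centralizer is a proper standard Levi subalgebra $\fl$. By Proposition \ref{family}, every $B$-module is an $L_k$-module.

Choose a simple root $\alpha_i$ which is not a root of $\fl$. For $n\geq0$, let $\pi_n$ be the Fock module of $\pi$ with highest weight $n\varpi_i|_\z$. By (\ref{wak}), the generating vector of $B_1\otimes\pi_n$ is a highest weight vector for $\hat\g$ of weight $n\varpi_i$. So the irreducible ordinary module with highest weight $n\varpi_i$ is an $L_k$-module for every $n$.

(2) This follows from (1) and Theorem \ref{cell}. \qed

\subsection{Simply laced Lie algebras}
In this subsection, $\g$ is simply laced and $\kappa=m/u$ in lowest terms. Write $\theta=\sum a_i\alpha_i$, and let $e_1,\dots,e_r$ be the exponents of $\g$.

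\begin{theorem}\label{ADE}
If $m$ belongs to the set $D(\g)$ of (\ref{list}), then $L_\g(-h^\vee+m/u,0)$ is quasi-lisse for every positive integer $u$ coprime to $m$.
\end{theorem}
\pf The roots in $\Delta_a$ are the $\alpha+nu\delta$, and $(\xi_k,\alpha+nu\delta)={\rm ht}(\alpha)+nm$. The number of positive roots of height $j$ is the number of exponents $\geq j$. Hence
$$d_k=\#\{\alpha>0\mid m\text{ divides }{\rm ht}(\alpha)\}=\sum_{i=1}^r\lfloor e_i/m\rfloor .$$
For $J\subset\{1,\dots,r\}$, put
$$m_J=1+\sum_{i\notin J}a_i,\qquad \zeta=\kappa\Lambda_0+\sum_{i\notin J}\varpi_i,$$
with $1\leq i\leq r$ in both sums. Then $(\zeta,\beta_0)=m-m_J+1$. So if $m\geq m_J$, then $\zeta=\zeta^+$ and its stabilizer is $W_J$.

Let $J$ be the set of zeros in the weighted Dynkin diagram of a distinguished nilpotent orbit. This orbit is the Richardson orbit of type $J$ \cite{CM}, so the cell of $w_J$ is finite by Theorem \ref{cells}(5). By Proposition \ref{which} and Theorem \ref{main}, it suffices to find such a $J$ with
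\begin{equation}\label{need}
m_J\leq m,\qquad \ell(w_J)=\sum_i\lfloor e_i/m\rfloor .
\end{equation}

For $m\geq h^\vee$, take $J=\emptyset$. This covers type $A$. In type $E$, the remaining values are given below, with Bourbaki's numbering and the diagrams of \cite[Section 8.4]{CM}. The exponents are $1,4,5,7,8,11$ for $E_6$; $1,5,7,9,11,13,17$ for $E_7$; and $1,7,11,13,17,19,23,29$ for $E_8$.
$$\begin{array}{c|c|l|c|c}
\text{orbit} & m & J & m_J & \ell(w_J)\\ \hline
E_6(a_1) & 9,10,11 & 4 & 9 & 1\\
E_6(a_3) & 6,7 & 2,3,5 & 6 & 3\\ \hline
E_7(a_1) & 14,\dots,17 & 4 & 14 & 1\\
E_7(a_2) & 12,13 & 4,6 & 12 & 2\\
E_7(a_3) & 10,11 & 2,3,5 & 10 & 3\\
E_7(a_4) & 8 & 2,3,5,6 & 8 & 5\\
E_7(a_5) & 6 & 1,2,3,5,6 & 6 & 7\\ \hline
E_8(a_1) & 24,\dots,29 & 4 & 24 & 1\\
E_8(a_2) & 20,\dots,23 & 4,6 & 20 & 2\\
E_8(a_3) & 18,19 & 2,3,5 & 18 & 3\\
E_8(a_4) & 15,16,17 & 2,3,5,7 & 15 & 4\\
E_8(b_4) & 14 & 2,3,5,6 & 14 & 5\\
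E_8(a_5) & 12,13 & 2,3,5,6,8 & 12 & 6\\
E_8(a_6) & 10,11 & 1,2,3,5,6,8 & 10 & 8\\
E_8(b_6) & 9 & 1,2,3,5,6,7 & 9 & 10\\
E_8(a_7) & 6 & 1,2,3,4,6,7,8 & 6 & 16
\end{array}$$
Condition (\ref{need}) holds in every row.

In type $D_n$, the exponents are $1,3,\dots,2n-3$ and $n-1$. The distinguished orbits correspond to the partitions $\lambda_1>\dots>\lambda_t$ of $2n$ into distinct odd parts. For such an orbit, the formulas of \cite[Sections 5.3 and 6.1]{CM} give
$$m_J=\lambda_1-1,\qquad \ell(w_J)=\tfrac12\sum_i(i-1)\lambda_i-\tfrac t4 .$$
For $m<2n-2$, we use the following partitions. The last column is the common value of the two sides of the equation in (\ref{need}).
$$\begin{array}{l|l|l}
m\text{ odd},\ m>n & (m,\,2n-m) & (2n-m-1)/2\\
m\text{ even},\ m\geq n & (m+1,\,2n-m-1) & (2n-m-2)/2\\
m\text{ even},\ \frac{2n+2}3\leq m\leq n-2 & (m+1,\,m-1,\,2n-2m-1,\,1) & 2n-1-3m/2
\end{array}$$
In each case $m_J\leq m$. \qed

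\vskip.25cm
The case $\g=D_4$ of the next corollary is the conjecture of \cite{AV}.

\begin{corollary}\label{unique}
Let $(\g,m)$ be one of $(D_4,4)$, $(E_6,9)$, $(E_7,14)$, $(E_8,24)$. For every $u$ coprime to $m$, the algebra $L_\g(-h^\vee+m/u,0)$ is quasi-lisse and is its own unique irreducible ordinary module.
\end{corollary}
\pf Let $j$ be the branch node of the Dynkin diagram. Then $a_j$ is larger than all other $a_i$, and $m=h^\vee-a_j$. The proof of Theorem \ref{ADE} shows that $L_k$ is quasi-lisse and that $s_j\in\bc_k$.

Let $L[\xi]$ be an irreducible ordinary $L_k$-module. By Theorems \ref{cell} and \ref{cells}(4), $w(\xi)\neq1$ has a unique reduced expression. It therefore has only one right descent. So at most one of the nonnegative integers $(\xi^+,\beta_0)$, $(\xi^+,\alpha_i)$ is zero. Since
$$(\xi^+,\beta_0)+\sum_ia_i(\xi^+,\alpha_i)=h^\vee-a_j,$$
we must have $(\xi^+,\alpha_j)=0$, with all the others equal to $1$. This determines $\xi^+$ modulo $\R\delta$, and shows that the reduced expression of $w(\xi)$ ends with $s_j$. It begins with $s_0$, because $\bar\xi$ is strictly dominant. The affine Dynkin diagram is a simply laced tree, so $w(\xi)$ is the product along the unique path from $0$ to $j$. Hence $\bar\xi$ is uniquely determined. \qed

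\vskip.25cm
Finally, let $\cW^k(\g)$ be the universal principal $W$-algebra, and let $\cW_k(\g)$ be its simple graded quotient.

\begin{corollary}\label{walg}
(1) If $m\in D(\g)$ and $u\geq m$, then $X_{L_k}$ is the whole nilpotent cone.\\
(2) Let $p,q$ be coprime positive integers with $\min(p,q)\in D(\g)$. Then $\cW_{-h^\vee+p/q}(\g)$ is $C_2$-cofinite.
\end{corollary}
\pf Let $H$ be the principal Drinfeld--Sokolov reduction, and let $\mathcal S$ be the Slodowy slice at a principal nilpotent element $f$. By \cite{A}, $H$ is exact on $\g$-locally finite modules in $\cO$, we have $H(V^k)=\cW^k(\g)$, and $X_{H(L_k)}=X_{L_k}\cap\mathcal S$.

Assume that $m\in D(\g)$ and $\kappa\leq1$. The reduction of the Weyl module with highest weight $\lambda$ has lowest conformal weight $\frac{(\lambda,\lambda+2\rho)}{2\kappa}-(\lambda,\rho)$ (see \cite{ACL}). This is positive for $\lambda\neq0$. The ideal $N_k$ has an increasing filtration whose factors are quotients of Weyl modules with $\lambda\neq0$. Hence $\1\notin H(N_k)$, and $H(L_k)$ is a nonzero graded quotient of $\cW^k(\g)$.

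So $X_{L_k}$ meets $\mathcal S$. By Theorem \ref{ADE}, $X_{L_k}$ lies in the nilpotent cone, which meets $\mathcal S$ only in $f$. This proves (1). It also shows that $X_{H(L_k)}$ is a point, so that $H(L_k)$ and its quotient $\cW_k(\g)$ are $C_2$-cofinite. Thus (2) holds for $p\leq q$. The case $p>q$ follows from Feigin--Frenkel duality, which identifies the algebras $\cW^k(\g)$ at $\kappa$ and at $1/\kappa$ for all $\kappa\neq0$ (see \cite{ACL}). \qed

\begin{remark}{\rm
Three questions are left open. We have not shown that $L_k$ fails to be quasi-lisse when $\bc_k$ is infinite; by Theorem \ref{main}(1), it would suffice to prove the converse of Theorem \ref{cell}. We have determined $X_{L_k}$ only in the range of Corollary \ref{walg}(1). And we make no claim about the rationality of the algebras in Corollary \ref{walg}(2).}
\end{remark}

\end{document}
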